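# The nonuniqueness phase of the random-cluster model on nonamenable graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Häggström, Jonasson and Lyons asked whether the random-cluster model with $q\ge1$ on a nonamenable graph always has an interval of parameters with infinitely many infinite clusters. We show that for Cayley graphs the answer is yes if and only if $q\le2$. For $1\le q\le 2$, on every nonamenable unimodular transitive graph, the free and wired models have a common critical value, the transition there is continuous, and connection probabilities still decay exponentially on an interval above it. For every $q>2$, we construct a one-ended nonamenable Cayley graph on which neither model ever has more than one infinite cluster.

## 1. Introduction

The random-cluster model of Fortuin and Kasteleyn [13] places Bernoulli percolation ($q=1$), the Ising model ($q=2$) and the Potts models in a single family. On $\mathbb Z^d$, its free and wired measures have at most one infinite cluster. On a nonamenable graph they may have infinitely many. Häggström, Jonasson and Lyons [17] therefore studied four critical values: the thresholds $p_c^{\rm free},p_c^{\rm wired}$ for existence of an infinite cluster, and $p_u^{\rm free},p_u^{\rm wired}$ for its uniqueness. They asked whether
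$$p_c^{\rm free}(q)<p_u^{\rm free}(q)\qquad\text{and}\qquad p_c^{\rm wired}(q)<p_u^{\rm wired}(q)\tag{1.1}$$
for all $q\ge1$ on every nonamenable quasi-transitive graph with one end. The case $q=1$ is the conjecture of Benjamini and Schramm [6], recently proved by OpenAI [24]. We find that the answer changes at $q=2$.

- For $1\le q\le2$, there is a **nonuniqueness phase** on every nonamenable unimodular transitive graph, and so on every nonamenable Cayley graph. More precisely, $p_c^{\rm wired}=p_c^{\rm free}<p_u^{\rm wired}\le p_u^{\rm free}$ (Theorem 4.1).
- For every real $q>2$, **both inequalities in (1.1) fail** on some one-ended nonamenable Cayley graph (Theorem 5.1).
- In the setting of the first result, the transition is **continuous** and the susceptibility has its **mean-field exponent**. For the Ising model, the free state differs from the mixture of the plus and minus states on an interval of temperatures (Corollary 4.7).

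The positive results do not cover graphs that are nonunimodular or only quasi-transitive.

Before [24], the case $q=1$ was known for several classes, including planar [7], hyperbolic [18] and nonunimodular [19] graphs. For $q>1$, intermediate phases had been obtained under quantitative hypotheses on the graph by Newman and Wu [23] and Schonmann [26], and for regular hyperbolic tilings in [17]. Jonasson [21] showed that the free and wired measures differ on an interval when $q$ is large. Hutchcroft [20] proved that the Ising transition is continuous on nonamenable unimodular transitive graphs, and deduced an intermediate phase for planar ones with transitive dual. The value $q=2$ is also the threshold for a discontinuous transition on complete graphs [9] and wired trees [16].

Section 2 collects background. Section 3 proves an estimate on finite clusters that holds for all $q\ge1$. Section 4 combines it with an extension of Aizenman's backbone expansion [2] to $q\le2$. Section 5, which is independent of Sections 3 and 4, contains the examples.

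The estimate of Section 3 may be useful elsewhere, so we state it here. Fix $q\ge1$ and $p\in(0,1)$ on a nonamenable unimodular transitive graph. Let $T_N(x,y)$ be the probability, under the free measure, that $x$ and $y$ lie in a common cluster with at most $N$ vertices. Then
$$\liminf_{N\to\infty}\frac{\log\|T_N\|_{\ell^2\to\ell^2}}{\log N}=0 .$$
Two ideas in the proof come from [24]. One is to build connections whose cost is negligible compared with how widely they spread their endpoints. The other is that such connections contribute little to an operator norm. The argument of [24] exchanges pieces between independent percolation configurations and uses the BK inequality, which fails for $q>1$. We instead concatenate whole clusters, which needs only the FKG lattice condition. No result of [24] is used.

## 2. Background

General references are Grimmett [14] and [17] for Sections 2.1 and 2.2, and [5] for Section 2.3. Throughout, $q\ge1$.

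### 2.1. The model on finite graphs

A **network** $H$ is a finite loopless multigraph with edge weights $v_e\ge0$. A configuration $\omega$ is identified with its set of open edges, and $\kappa(\omega)$ is its number of clusters. The random-cluster measure is
$$\phi_H(\omega)\propto q^{\kappa(\omega)}\prod_{e\in\omega}v_e .$$
We write $K_x$ for the cluster of $x$, $|K_x|$ for its number of vertices, and $\tau_H(x,y):=\phi_H(x\leftrightarrow y)$.

The measure satisfies the FKG inequality and increases stochastically with each weight. Given the other edges, $e$ is open with probability $v_e/(1+v_e)$ if its endpoints are connected, and $v_e/(q+v_e)$ otherwise. Given a cluster, the rest of the configuration is a random-cluster configuration on the remaining vertices. If $e=xy$ and $X$ does not depend on the state $\omega_e$ of $e$, then
$$\phi_H[X\omega_e]=\frac{v_e}{1+v_e}\,\phi_H\Big[X\Big(\frac1q+\frac{q-1}{q}\mathbf 1_{x\leftrightarrow y}\Big)\Big].\tag{2.1}$$

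For a vertex set $S$, let $I(S)$ be the probability that every edge meeting $S$ is closed. Conditioning on the edges that meet both $S$ and $S'$ being closed, and applying FKG, gives
$$I(S\cup S')\,I(S\cap S')\ge I(S)\,I(S').\tag{2.2}$$
An **animal** is a finite connected subgraph. If all weights equal $v$, the probability that an animal $K$ is a cluster is
$$P(K)=v^{|E(K)|}q^{1-|K|}\,I(V(K)).\tag{2.3}$$

### 2.2. The model on infinite graphs

Let $G=(V,E)$ be an infinite connected transitive graph of degree $D$, with a fixed vertex $o$. Give every edge the weight $v=p/(1-p)$. For finite $\Lambda\subset V$, let $\phi_\Lambda$ be the measure on the induced subgraph. Let $\phi^{\rm w}_\Lambda$ be the measure on the network in which $V\setminus\Lambda$ is contracted to one vertex $g$. Setting the weights at $g$ to zero turns $\phi^{\rm w}_\Lambda$ into $\phi_\Lambda$.

As $\Lambda\uparrow V$, these measures converge monotonically to the **free** and **wired** measures $\mathsf{FRC}_p\preccurlyeq\mathsf{WRC}_p$. Both are invariant and ergodic, and $\mathsf{FRC}_p$ is left-continuous in $p$. Moreover, $\phi^{\rm w}_\Lambda(o\leftrightarrow g)$ decreases to $\mathsf{WRC}_p(|K_o|=\infty)$, and the two measures coincide when this limit is zero [3].

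Under either measure, the number of infinite clusters is a.s. $0$, $1$ or $\infty$. The values $p_c$ and $p_u$ are the infima of those $p$ for which this number is nonzero, respectively one. On $G$, the notation $x\leftrightarrow y$ always refers to a finite open path. Put
$$\tau_p(x,y):=\mathsf{FRC}_p(x\leftrightarrow y),\qquad \chi(p):=\sum_y\tau_p(o,y).$$

### 2.3. Unimodular nonamenable graphs

Suppose that $G$ is unimodular, as every Cayley graph is. The mass-transport principle says that a nonnegative automorphism-invariant kernel $A$ on $V\times V$ has equal row and column sums. We call their common value $|A|$. The operator norm on $\ell^2(V)$ then satisfies $\|A\|\le|A|$. The norm of a nonnegative kernel increases with its entries. If $G$ is nonamenable, the transition kernel of simple random walk has norm $\rho<1$, the growth of $G$ is exponential, and $0<p_c^{\rm free}<1$.

We shall use the following two results.

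**Proposition 2.1** (Hutchcroft [20, Theorem 1.10]). *If $G$ is unimodular, transitive and of exponential growth, then for each $q\ge1$ there are $C,\delta>0$ such that $\mathsf{FRC}_p(|K_o|\ge n)\le Cn^{-\delta}$ for all $n\geq1$ and $p\le p_c^{\rm free}$.*

**Proposition 2.2** (Lyons and Schramm [22, Theorem 4.1]). *If an invariant, ergodic, insertion-tolerant percolation on a Cayley graph has more than one infinite cluster a.s., then the infimum of its two-point connection probabilities is zero.*

## 3. Finite clusters on nonamenable graphs

**Theorem 3.1.** *Let $G$ be nonamenable, unimodular and transitive, let $q\ge1$ and $0<p<1$, and put*
$$T_N(x,y):=\mathsf{FRC}_p(x\leftrightarrow y,\ |K_x|\le N).$$
*There is no $\alpha>0$ such that $\|T_N\|\ge N^\alpha$ for all large $N$.*

In this section, $P$ and $I$ refer to $\mathsf{FRC}_p$, for which (2.2) and (2.3) remain valid. Constants $c,C$ depend only on $G,p,q$.

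A **piece** is a triple $(K,x,y)$ consisting of an animal and two of its vertices, the entrance $x$ and the exit $y$. A **weight** is a nonnegative invariant function $\mu$ on pieces. Its kernel is $\mu(x,y):=\sum_K\mu(K,x,y)$, and $|\mu|$ and $\|\mu\|$ refer to this kernel. We call $\mu$ **$M$-admissible** if
$$\mu(K,x,y)\le P(K)\mathbf 1_{|K|\le M}.$$
This implies $|\mu|\le M$.

A real number $a$ is **attainable** if for every $R$ there are $M\ge R$, $Q\ge M^R$ and an $M$-admissible weight $\mu$ with
$$|\mu|\ge Q^{-a},\qquad \|\mu\|\le|\mu|/Q .\tag{3.1}$$
Thus $a$ measures the cost of spreading out the exit of a cluster.

Let $\varsigma_n(K,x,y)$ be the probability that an $n$-step simple random walk from $x$ has trace $K$ and ends at $y$. Then $|\varsigma_n|=1$ and $\|\varsigma_n\|=\rho^n$. By finite energy, $c^{n+1}\varsigma_n$ is $(n+1)$-admissible. Taking $Q=\rho^{-n}$ shows that some $a$ is attainable. No negative number is attainable, since $|\mu|\le M\le Q^{1/R}$. Theorem 3.1 therefore follows by repeated use of the next lemma.

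**Lemma 3.2.** *Suppose that $\|T_N\|\ge N^\alpha$ for all large $N$, where $\alpha>0$. If $a\ge0$ is attainable, then so is $a-\alpha/30$.*

*Proof.* We join samples from $\mu$ to clusters of size at most $Q^{1/10}$ by short random walks. Each inserted cluster gains a power of $Q$, while each junction costs only a power of $M$.

Fix an integer $j\ge2$, and take $R$ large in terms of $j$, $a$ and $\alpha$. Choose $M,Q,\mu$ as in (3.1). After multiplying $\mu$ by a constant, we may assume that $|\mu|=Q^{-a}\le1$. Put
$$N:=Q^{1/10},\qquad T:=T_N,\qquad k:=\Big\lceil\frac{3\log M}{\log(1/\rho)}\Big\rceil,\qquad J(x,y):=\mathbf 1_{\operatorname{dist}(x,y)\le2k}.$$
Then $\rho^k\le M^{-3}$, $\|J\|\le M^C$, $k+1\le M\le N$ and $N^\alpha\le\|T\|\le N$.

**Step 1: Splittings.** A **splitting** of a piece $(\Gamma,x,z)$ is a decomposition of $\Gamma$ into three disjoint animals $A,\eta,B$ and two paths, with the following properties. We have $x\in A$, $z\in B$ and $|\eta|\le M$. One path joins $A$ to $\eta$, and the other joins $\eta$ to $B$. Each has between $1$ and $k$ edges, and their interiors are disjoint from each other and from the three animals.

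Let $u',w'$ be the endpoints in $\eta$ of the first and second paths. The **value** of the splitting is
$$\frac{P(A)P(B)}{P(\Gamma)}\sum_{\substack{\operatorname{dist}(u,u')\le k\\ \operatorname{dist}(w,w')\le k}}\mu(\eta,u,w).$$
Let $m(\Gamma,x,z)$ be the total value of all splittings.

By (2.2), (2.3) and finite energy, $P(\Gamma)\ge c^kP(A)P(\eta)P(B)$. Hence each value is at most $M^C$. Also, at most $M^C$ paths of length at most $k$ start at a given vertex. Summing over the five parts of a splitting therefore gives
$$\sum_{|K|\le N}P(K)\,m(K,x,y)\le M^C\,(TJ\mu JT)(x,y).\tag{3.2}$$

Call a splitting **early** if $m(A,x,y')\le1$, where $y'$ is the vertex of $A$ at which the first path starts. We claim that, for every piece,
$$\text{the total value of its early splittings is at most }M^C.\tag{3.3}$$
List the bridges of $\Gamma$ that separate $x$ from $z$ in their natural order $e_1,e_2,\dots$. A splitting is determined by the indices $s_1\le s_2<s_3\le s_4$ of the first and last edges of its two paths, and $s_4-s_1\le M+2k$. Let $s$ be the largest $s_1$ among the early splittings. Let $A^*$ be the component of $x$ in $\Gamma-e_s$, and let $y^*$ be the endpoint of $e_s$ in $A^*$. Then $m(A^*,x,y^*)\le1$.

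At most $M^C$ splittings have $s_1\le s\le s_4$, and together they contribute at most $M^C$. The splittings with $s_4<s$ restrict to distinct splittings of $(A^*,x,y^*)$, with $B$ replaced by $B\cap A^*$. Since $\Gamma=A^*\cup B$, equations (2.2) and (2.3) give
$$\frac{P(B)}{P(\Gamma)}\le\frac{P(B\cap A^*)}{P(A^*)} .$$
Restriction thus does not decrease the value, so these splittings contribute at most $1$. This proves (3.3).

**Step 2: Good pieces.** Starting from $y$, run a $k$-step walk and then sample from $\mu/|\mu|$ a piece whose entrance is the endpoint of the walk. Let $Y_+(y,w)$ be the probability that this piece contains $w$. Define $Y_-$ in the same way, with exit in place of entrance. Each kernel is the $k$-step transition kernel times a kernel with row sums at most $M$. Hence $\|Y_\pm\|\le M\rho^k\le M^{-2}$.

A piece $(K,x,y)$ with $|K|\le N$ is **good** if

1. $\operatorname{dist}(x,y)>2k$;
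2. $\sum_{w\in K}Y_+(y,w)\le1/M$ and $\sum_{w\in K}Y_-(x,w)\le1/M$;
3. $m(K,x,y')\le1$ for every $y'\in K$ within distance $k$ of $y$.

Let $\beta(K,x,y)$ equal $P(K)$ on good pieces and zero elsewhere. Markov's inequality and (3.2) give the entrywise bound
$$T-\beta\le J+M\,TY_+^*+M\,Y_-T+M^C\,TJ\mu JTJ .$$
The right-hand side has norm at most
$$M^C+\big(2/M+M^CN/Q\big)\|T\|\le\|T\|/2$$
when $R$ is large. Consequently,
$$|\beta|\ge\|\beta\|\ge N^\alpha/2 .\tag{3.4}$$

**Step 3: Chains.** A **chain** with $j$ links is a sequence of $4j+1$ pieces
$$K_0,\ \sigma_1,\eta_1,\sigma_1',\ K_1,\ \dots,\ \sigma_j,\eta_j,\sigma_j',\ K_j,$$
in which the exit of each piece is the entrance of the next. Its mass is the product of $\beta$ over the $K_i$, of $\mu$ over the $\eta_i$, and of $\varsigma_k$ over the $\sigma_i$ and $\sigma_i'$. It is **valid** if any two nonconsecutive pieces are vertex-disjoint.

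Dividing by $|\beta|^{j+1}|\mu|^j$ and fixing any one entrance or exit at $o$ gives a probability measure on chains. By mass transport, the probability of an invariant event does not depend on which vertex is fixed. We show that a chain is valid with probability at least $1/2$.

Consider two pieces whose sizes are bounded by $n_1$ and $n_2$. Suppose that a piece with normalized weight $\nu$ lies strictly between them, and fix its entrance at $o$. The expected number of common vertices of the two pieces is then $(\nu A_2A_1)(o,o)$. Here $A_1(w,o)$ is the probability that the earlier piece contains $w$, and $A_2(z,w)$ is the probability that the later one contains $w$ given that the intermediate exit is $z$. Since $|A_i|\le n_i$, the two pieces meet with probability at most $n_1n_2\|\nu\|$.

Every nonconsecutive pair is covered by one of the following cases.

- If some $\eta_i$ lies strictly between them, they meet with probability at most $N^2/Q$.
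- The pairs $(\eta_i,\sigma_{i+1})$, $(\sigma_i',\eta_{i+1})$ and $(\eta_i,\eta_{i+1})$ have a walk between them. They meet with probability at most $M^2\rho^k\le1/M$.
- The pairs $(K_{i-1},\eta_i)$ and $(\eta_i,K_i)$ meet with probability at most $1/M$, by condition 2.
- The pair $(\sigma_i',\sigma_{i+1})$ is disjoint, by condition 1.

A union bound proves the assertion.

**Step 4: Turning chains into clusters.** In a valid chain, replace each $\sigma_i$ by a path inside it that joins $K_{i-1}$ to $\eta_i$ and has no interior vertex in either. Treat each $\sigma_i'$ likewise. The union of these paths with all the $K_i$ and $\eta_i$ is an animal $\Gamma$. With the entrance $x$ of $K_0$ and the exit $z$ of $K_j$, it forms a piece, which we call a **realization** of the chain.

Let $\nu_j(\Gamma,x,z)$ be the total mass of the valid chains with $j$ links that have this realization. We claim that
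$$\nu_j(\Gamma,x,z)\le M^{C_1j}P(\Gamma),\tag{3.5}$$
where $C_1$ does not depend on $j$. For $j=0$, this says that $\beta\le P$.

For the inductive step, the first link gives a splitting of $(\Gamma,x,z)$ with $A=K_0$ and $\eta=\eta_1$, in which $B$ realizes the rest of the chain. This splitting is early by condition 3. Given the splitting, there are at most $M^C$ choices for the exit of $K_0$ and the entrance of $K_1$, because each is within distance $k$ of an endpoint of one of the two paths. The entrance and exit of $\eta_1$ are among those summed over in the value, and each walk has total mass at most $1$. The splitting therefore contributes at most $M^{C+C_1(j-1)}P(\Gamma)$ times its value. Now (3.3) gives (3.5) if $C_1$ is large enough.

Divide the mass of each valid chain equally among its realizations, and multiply by $M^{-C_1j}$. This defines a weight $\mu'$. It is $Q$-admissible by (3.5), since $(4j+1)N\le Q$. Step 3 and (3.4) give
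$$|\mu'|\ge\tfrac12M^{-C_1j}|\beta|^{j+1}|\mu|^j\ge Q^{-j(a-\alpha/20)} .$$
Its kernel is at most $M^{-C_1j}\beta(\varsigma_k\mu\varsigma_k\beta)^j$, so $\|\mu'\|\le2Q^{-j}|\mu'|$.

Thus (3.1) holds for $\mu'$ with $M':=Q$, $Q':=Q^j/2\ge(M')^{j-1}$ and exponent $a-\alpha/30$. Since $j$ was arbitrary, the lemma follows. $\square$

## 4. The critical values for $q\le2$

**Theorem 4.1.** *Let $G$ be nonamenable, unimodular and transitive, and let $1\le q\le2$.*

*(i) We have $p_c^{\rm wired}=p_c^{\rm free}=:p_c$. At $p_c$, the free and wired measures coincide and have no infinite cluster.*

*(ii) There is $p_1>p_c$ such that the kernel $\mathsf{WRC}_{p_1}(x\leftrightarrow y)$ is bounded on $\ell^2(V)$ and decays exponentially in $\operatorname{dist}(x,y)$. For $p\in(p_c,p_1]$, both measures a.s. have infinitely many infinite clusters.*

*(iii) As $p\uparrow p_c$, we have $\chi(p)\asymp(p_c-p)^{-1}$.*

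These hypotheses are in force throughout the section. Until (i) is proved, $p_c$ means $p_c^{\rm free}$. Put $v_c:=p_c/(1-p_c)$ and $d:=D+1$.

We begin with a path expansion. For $q=2$, it is Aizenman's backbone expansion [2], written through uniformly chosen subgraphs of prescribed parity as in Grimmett and Janson [15].

Let $H$ be a network, and fix an order of the edges at each vertex. The **search** of an edge set $F$ from a vertex $x$ proceeds as follows. At each step it inspects the first uninspected edge at its current position. It crosses that edge if it belongs to $F$, and otherwise stays put. It stops when no uninspected edge remains at its position. If the odd-degree vertices of $F$ form the set $\{x\}\triangle\{y\}$, parity forces the search to stop at $y$.

A **history** $\gamma:x\to z$ is the record of the first $|\gamma|\ge0$ steps of some search from $x$, ending at position $z$. Let $B_\gamma$ be the set of inspected edges and $F_\gamma$ the set of crossed edges. The search of $F$ begins with $\gamma$ exactly when $F\cap B_\gamma=F_\gamma$.

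Let $b(\omega):=|\omega|-|V(H)|+\kappa(\omega)$ be the cycle rank, and define
$$\pi_\gamma(\omega):=\mathbf 1_{F_\gamma\subseteq\omega}\,2^{\,b(\omega\setminus B_\gamma)-b(\omega)},\qquad w_H(\gamma):=\phi_H[\pi_\gamma].$$
If $x\leftrightarrow y$ in $\omega$, then $\omega$ has $2^{b(\omega)}$ subsets with odd set $\{x\}\triangle\{y\}$. Choose one uniformly, and call its search the **search from $x$ to $y$**. By counting, the probability given $\omega$ that it begins with $\gamma:x\to z$ is
$$\pi_\gamma(\omega)\,\mathbf 1\{z\leftrightarrow y\text{ in }\omega\setminus B_\gamma\}.\tag{4.1}$$
This expression vanishes if $x\not\leftrightarrow y$. The search is at $y$ at most $\deg(y)+1$ times. Therefore
$$\sum_{\gamma:x\to y}{}^{\!*}\ \pi_\gamma=\mathbf 1_{x\leftrightarrow y},\qquad \sum_{\gamma:x\to y}\pi_\gamma\le(\deg(y)+1)\,\mathbf 1_{x\leftrightarrow y},\tag{4.2}$$
where the star restricts the sum to histories that are at $y$ only at their end.

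**Lemma 4.2.** *Let $F_\gamma\subseteq S\subseteq B_\gamma$. There is a decreasing function $\psi^S_\gamma\ge0$, which vanishes unless $S$ is closed and involves only the weights in $S$, such that for every function $f$,*
$$\phi_H[\pi_\gamma\, f(\omega\setminus B_\gamma)]=\phi_H[\psi_\gamma^S\, f(\omega\setminus B_\gamma)].$$
*Moreover:*

*(a) If $f$ is increasing, this quantity is at most $w_H(\gamma)\phi_H[f]$.*

*(b) $w_H(\gamma)$ is nonincreasing in the weight of each edge outside $F_\gamma$.*

*(c) Multiplying all weights by $s\ge1$ multiplies $w_H(\gamma)$ by at most $s^{|\gamma|}$.*

*Proof.* We have $\phi_H(\omega)\propto q^{b(\omega)}\prod_{e\in\omega}(v_e/q)$. Summing over the open subset $\zeta$ of $S$ gives the identity, with
$$\psi_\gamma^S(\omega):=\mathbf 1_{\omega\cap S=\emptyset}\;2^{\,b(\omega\setminus B_\gamma)-b(\omega)}\sum_{F_\gamma\subseteq\zeta\subseteq S}\Big(\frac q2\Big)^{b(\omega\cup\zeta)-b(\omega)}\prod_{e\in\zeta}\frac{v_e}q .$$
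An edge that closes a cycle in one configuration does so in every larger one. Hence both $b(\omega)-b(\omega\setminus B_\gamma)$ and $b(\omega\cup\zeta)-b(\omega)$ increase with $\omega$, as long as $\omega\cap S=\emptyset$. Because $q\le2$, the function $\psi_\gamma^S$ is decreasing. FKG now gives (a). Stochastic monotonicity, applied with $S=F_\gamma$, gives (b) and (c). $\square$

We record three consequences. First, by (b) and (4.2), for any subnetwork $H'$ of $H$,
$$\sum_{\gamma:x\to y,\ F_\gamma\subseteq E(H')}{}^{\!\!*}\ w_H(\gamma)\le\tau_{H'}(x,y).\tag{4.3}$$
Second, in a finite $\Lambda\subset V$, equation (4.1) and (a) show that for each $\gamma:x\to z$,
$$\sum_{\gamma':x\to y\text{ extending }\gamma}w_\Lambda(\gamma')\le d\,w_\Lambda(\gamma)\,\tau_p(z,y).\tag{4.4}$$
Third, $\binom{|\gamma|}{l}$ counts the choices of $l$ proper initial segments of $\gamma$. Applying (4.4) repeatedly, starting from the end, gives for $\epsilon>0$
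$$\sum_{\gamma:x\to y}(1+\epsilon)^{|\gamma|}w_\Lambda(\gamma)\le\sum_{l\ge0}\epsilon^l(d\tau_p)^{l+1}(x,y).\tag{4.5}$$
Powers of kernels always mean operator powers.

The next proof follows Duminil-Copin and Tassion [11].

**Proposition 4.3.** *If $p<p_c$, then $\chi(p)<\infty$.*

*Proof.* For finite $S\ni o$, let $\partial S$ be its inner vertex boundary, and put $\varphi_p(S):=\sum_{z\in\partial S}\tau_S(o,z)$. In a finite $\Lambda$, stop the search from $x$ when it first reaches the boundary of a translate of $S$ rooted at $x$. Lemma 4.2(a) and (4.3) show that $\chi_\Lambda:=\max_x\sum_y\tau_\Lambda(x,y)$ satisfies
$$\chi_\Lambda\le|S|+\varphi_p(S)\chi_\Lambda .$$
Thus, if $\chi(p_0)=\infty$, then $\varphi_p(S)\ge1$ for all $S$ and all $p\ge p_0$.

Let $\mathcal A:=\{o\leftrightarrow\partial\Lambda\}$. Monotonicity gives
$$\operatorname{Cov}(\mathbf 1_{\mathcal A},\omega_e)\ge\phi_\Lambda[\omega_e]\,\phi_\Lambda(e\text{ is closed and pivotal for }\mathcal A).$$
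Condition on the set $S$ of vertices not connected to $\partial\Lambda$. If $o\in S$, the expected number of closed pivotal edges is at least $\varphi_p(S)$. So for $p\ge p_0$,
$$\frac{\mathrm d}{\mathrm dv}\phi_\Lambda(\mathcal A)=\frac1v\sum_e\operatorname{Cov}(\mathbf 1_{\mathcal A},\omega_e)\ge\frac{1-\phi_\Lambda(\mathcal A)}{q+v}.$$
Integrating gives a positive lower bound on $\mathsf{FRC}_p(o\leftrightarrow\partial\Lambda)$, uniform in $\Lambda$, for each $p>p_0$. Hence $p_0\ge p_c$. $\square$

**Proposition 4.4.** $\|\tau_{p_c}\|<\infty$.

*Proof.* By Proposition 2.1, there is $\alpha>0$ such that, for large $N$ and $L:=\lfloor N^{2\alpha}\rfloor$,
$$(L+1)\,\mathsf{FRC}_{p_c}\big(|K_o|>N/(L+1)\big)\le\tfrac12 .$$
Let $p<p_c$, and let $\gamma$ be a history from $x$ in $\Lambda$ with $|\gamma|\le L$. The vertex $x$ and the endpoints of $B_\gamma$ make up at most $L+1$ vertices, and their clusters in $\omega\setminus B_\gamma$ cover $K_x$. Lemma 4.2(a) gives $\phi_\Lambda[\pi_\gamma\mathbf 1_{|K_x|>N}]\le w_\Lambda(\gamma)/2$. By (4.2),
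$$\sum_{\gamma:x\to z,\ |\gamma|\le L}w_\Lambda(\gamma)\le2d\,\phi_\Lambda(x\leftrightarrow z,\ |K_x|\le N).$$

The search from $x$ to $y$ either stops in fewer than $n$ steps or has an initial history of length $n$. Hence
$$\tau_\Lambda(x,y)\le\sum_{\gamma:x\to y,\ |\gamma|<n}w_\Lambda(\gamma)+\sum_z\ \sum_{\gamma:x\to z,\ |\gamma|=n}w_\Lambda(\gamma)\,\tau_p(z,y).$$
Average over $1\le n\le L$ and let $\Lambda\uparrow V$. With $T_N$ evaluated at $p$, we obtain $\tau_p\le2dT_N+(2d/L)T_N\tau_p$. Since $\|\tau_p\|\le\chi(p)<\infty$, it follows that
$$2d\,\|T_N\|\ge\big(\|\tau_p\|^{-1}+L^{-1}\big)^{-1}.$$

Suppose that $\|\tau_{p_c}\|=\infty$. As $p\uparrow p_c$, left-continuity gives $\tau_p\uparrow\tau_{p_c}$, so $\|\tau_p\|\to\infty$. The kernel $T_N$ is invariant, has finite range and consists of cylinder probabilities, so it converges in norm. At $p_c$ we therefore have $\|T_N\|\ge L/(2d)\ge N^\alpha$ for all large $N$. This contradicts Theorem 3.1. $\square$

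We now turn to the wired measure.

**Proposition 4.5.** $\mathsf{WRC}_{p_c}=\mathsf{FRC}_{p_c}$.

*Proof.* We first show that in any network $H$ with a distinguished vertex $g$, edges $e,f$ not incident to $g$ satisfy
$$\operatorname{Cov}(\omega_e,\omega_f)\le2\sum_{x\in e}\sum_{z\in f}\tau_{H-g}(x,z).\tag{4.6}$$
This is trivial for $e=f$, so let $e=xy\ne f$.

Run the search from $x$ to $g$ until it first reaches $g$. By Lemma 4.2(a), the histories that do not inspect $f$ contribute at most $\tau_H(x,g)\phi_H[\omega_f]$ to $\phi_H[\mathbf 1_{x\leftrightarrow g}\omega_f]$. The others visit an endpoint of $f$ before $g$. Stopping them at that visit and using (4.1) and (4.3), we get
$$\operatorname{Cov}(\mathbf 1_{x\leftrightarrow g},\omega_f)\le\sum_{z\in f}\tau_{H-g}(x,z).$$
Now write
$$\mathbf 1_{x\leftrightarrow y}=\mathbf 1_{x\leftrightarrow g}+\mathbf 1_{y\leftrightarrow g}-\mathbf 1_{\{x,y\}\leftrightarrow g}+\mathbf 1_{x\leftrightarrow y,\ x\not\leftrightarrow g}.\tag{4.7}$$
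The term with a minus sign contributes nonpositively to the covariance with $\omega_f$, by FKG. For the last term, condition on $K_x$. Unless $K_x$ meets $f$, this can only lower the probability that $f$ is open. The covariance of this term is thus at most $\sum_{z\in f}\phi_H(x\leftrightarrow z,\ x\not\leftrightarrow g)$. Conditioning on $K_g$ bounds this by $\sum_{z\in f}\tau_{H-g}(x,z)$. Together with (2.1), these estimates prove (4.6).

Suppose now that the two measures differ at $p_c$. Since they are ordered, some edge has $\mathsf{WRC}_{p_c}[\omega_e]-\mathsf{FRC}_{p_c}[\omega_e]=\delta>0$. At each vertex, put an automorphic image of this edge first in the order.

Let $\gamma$ be a history of length $n$ from $o$, and let $\Lambda$ contain the ball of radius $n+1$ about $o$. The inspections are made from at least $n/D$ vertices, so $B_\gamma$ contains at least $n/(2D)$ images of $e$. Let $X$ be the number of open edges in $B_\gamma$, and at $p_c$ put
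$$\Phi(t):=\log\phi_\Lambda[\mathrm e^{-tX}]-\log\phi^{\rm w}_\Lambda[\mathrm e^{-tX}],\qquad t\ge0 .$$
Tilting by $\mathrm e^{-tX}$ just lowers the weights in $B_\gamma$. So $\Phi'\ge0$ by monotonicity, and $\Phi'(0)\ge\delta n/(2D)$. Also, $-\Phi''$ is at most the variance of $X$ under the tilted wired measure. By (4.6), this variance is at most $4D\|\tau_{p_c}\|n$. It follows that $\Phi(\infty)\ge cn$, with $c>0$ independent of $n$, $\gamma$ and $\Lambda$. That is,
$$\phi_\Lambda^{\rm w}(B_\gamma\text{ closed})\le \mathrm e^{-cn}\phi_\Lambda(B_\gamma\text{ closed}).$$

Given that $B_\gamma$ is closed, the wired measure still dominates the free one. Lemma 4.2 with $S=B_\gamma$ therefore gives $\phi_\Lambda^{\rm w}[\pi_\gamma]\le \mathrm e^{-cn}\phi_\Lambda[\pi_\gamma]$. The search from $o$ to $g$ takes at least $n$ steps. By Lemma 4.2(c) and (4.2), for any $p\in(0,p_c)$,
$$\mathsf{WRC}_{p_c}(|K_o|=\infty)\le\sum_{|\gamma|=n}\phi^{\rm w}_\Lambda[\pi_\gamma]\le \mathrm e^{-cn}(v_c/v)^n\,d\,\chi(p).$$
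Choose $p$ with $v_c/v<\mathrm e^c$, and let $n\to\infty$. There is then no infinite wired cluster at $p_c$. The two measures must therefore coincide, a contradiction. $\square$

To control wired connections above $p_c$, we replace the boundary condition by a weak external field. Let $\phi_{\Lambda,h}$ and $\phi^{\rm w}_{\Lambda,h}$ be the measures obtained by joining every vertex of $\Lambda$ to $g$ with an additional **field edge** of weight $h$.

**Lemma 4.6.** *For $h>0$, the restrictions of $\phi_{\Lambda,h}$ and $\phi^{\rm w}_{\Lambda,h}$ to $E$ have the same limit as $\Lambda\uparrow V$. In particular, this limit dominates $\mathsf{WRC}_p$.*

*Proof.* Put the field edge first at each vertex. Let $a_l$ be the total $\phi_{\Lambda,h}$-weight of the histories from $x$ that avoid $g$ and have just reached their $l$-th distinct vertex.

Such a history $\gamma$ extends to a history $\gamma'$ by crossing the field edge $e$. For every $\omega$, we have $\pi_\gamma(\omega)\le2\pi_{\gamma'}(\omega\cup\{e\})$. Finite energy then gives $w(\gamma)\le2(1+q/h)w(\gamma')$. By (4.2), $\sum_la_l\le2(1+q/h)$.

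If $l<\operatorname{dist}(x,\partial\Lambda)$, stop the wired search from $x$ to $g$ when it reaches $g$ or its $l$-th distinct vertex. It has crossed no boundary edge, so Lemma 4.2(b) gives
$$\phi^{\rm w}_{\Lambda,h}(x\leftrightarrow g)\le\phi_{\Lambda,h}(x\leftrightarrow g)+a_l .$$
Minimizing over $l$ shows that the difference of these two probabilities tends to zero as $\Lambda\uparrow V$.

Now use (4.7). The expectation of its last term is that of $\tau_{\Lambda\setminus K_g}(x,y)$, a decreasing function of $\omega$. So the last two terms have no larger expectation in the wired measure than in the free one. The difference between the two probabilities of $x\leftrightarrow y$ therefore also tends to zero. By (2.1), the two monotone limits have the same edge marginals. As they are ordered, they are equal. $\square$

*Proof of Theorem 4.1.* Part (i) follows from Propositions 2.1 and 4.5 and the inequality $p_c^{\rm wired}\le p_c^{\rm free}$.

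For (ii), let $p>p_c$ and $h>0$, and put $\theta:=\sup_{\Lambda,x}\phi_{\Lambda,h}(x\leftrightarrow g)$. For every ball $\Delta$ about $o$, we have $\theta\le\phi^{\rm w}_{\Delta,h}(o\leftrightarrow g)$, and the right-hand side is continuous in $(p,h)$. By (i), $\theta\to0$ as $(p,h)\to(p_c,0)$.

Let $\omega_0$ be $\omega$ with the field edges removed. Let $\gamma$ be a history in the graph induced by $\Lambda$, and let $\psi:=\psi_\gamma^{F_\gamma}$ be defined in that graph. List the vertices visited by $\gamma$ as $u_1,\dots,u_r$, where $r\le|\gamma|+1$. Let $X_i$ be the indicator that the $\omega_0$-cluster of $u_i$ has an open field edge and contains no earlier $u_l$.

When $F_\gamma$ is closed, opening it raises $b(\omega)$ by at most $\sum_iX_i$ more than it raises $b(\omega_0)$. The calculation in Lemma 4.2 therefore gives
$$\phi_{\Lambda,h}[\pi_\gamma(\omega_0)]\le\phi_{\Lambda,h}\big[\psi(\omega_0)\,q^{X_1+\dots+X_r}\big].$$
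Condition on the $\omega_0$-clusters of $u_1,\dots,u_{r-1}$ and on their field edges. What remains is a random-cluster measure on a subnetwork. In it, $X_r$ is increasing with mean at most $\theta$, while $\psi$ is decreasing. By FKG, the factor $q^{X_r}$ can be removed at the cost of a factor $1+\theta$.

Remove the other factors in the same way. The law of $\omega_0$ dominates $\phi_\Lambda$ at $p_c$, so
$$\phi_{\Lambda,h}[\pi_\gamma(\omega_0)]\le(1+\theta)^{|\gamma|+1}(v/v_c)^{|\gamma|}\,w_{\Lambda}(\gamma),$$
where $w_\Lambda$ is evaluated at $p_c$.

Fix $\epsilon>0$ with $\epsilon d\|\tau_{p_c}\|<1$. Choose $p=p_1>p_c$ and $h>0$ so that $(1+\theta)v/v_c\le\sqrt{1+\epsilon}$. Sum over $\gamma:x\to y$, and use (4.2), (4.5) and Lemma 4.6. Since $x\leftrightarrow y$ is an increasing union of increasing cylinder events, we obtain
$$\mathsf{WRC}_{p_1}(x\leftrightarrow y)\le2(1+\epsilon)^{-\operatorname{dist}(x,y)/2}\sum_{l\ge0}\epsilon^l(d\tau_{p_c})^{l+1}(x,y).$$
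The series converges in operator norm. This proves boundedness and exponential decay, for both measures and all $p\le p_1$. By FKG, a unique infinite cluster would keep connection probabilities bounded away from zero. Part (ii) follows.

For (iii), Lemma 4.2(c) and (4.5) show that the susceptibility is finite at weight $(1+\epsilon)v$ whenever $\epsilon d\chi(p)<1$. Hence $\chi(p)\ge v/(d(v_c-v))$.

For the upper bound we follow Aizenman and Newman [4], with constants uniform in $p\in[p_c/2,p_c)$. If $x\leftrightarrow z$ and $\gamma$ is a history from $x$, then $z$ is connected off $B_\gamma$ to a vertex within distance $1$ of some position of $\gamma$. Lemma 4.2(a), (4.4) and finite energy thus give
$$\mathsf{FRC}_p(x\leftrightarrow y,\ x\leftrightarrow z)\le C\sum_u\tau_p(x,u)\tau_p(u,y)\tau_p(u,z).$$
By (2.2), two disjoint animals $K,K'$ are both clusters with probability at least $P(K)P(K')$. Subtracting the intersecting pairs by means of the last display, we get
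$$\mathsf{FRC}_p\big[|K_o||K_y|\mathbf 1_{o\not\leftrightarrow y}\big]\ge\chi(p)^2\big(1-C\tau_{p_c}^4(o,y)\big).$$
Since $\tau_{p_c}^4(o,\cdot)\in\ell^2(V)$, we can fix $y$ so that the last factor is at least $1/2$.

Open the edges of a fixed path from $o$ to $y$ one at a time, stopping just before the two clusters merge. Finite energy and transitivity give
$$\sum_{z\sim o}\mathsf{FRC}_p\big[|K_o||K_z|\mathbf 1_{o\not\leftrightarrow z}\big]\ge c\chi(p)^2 .$$
By mass transport, the left-hand side is the sum over $x$ of the expected number of closed pivotal edges for $o\leftrightarrow x$. The pivotal inequality from the proof of Proposition 4.3, with Fatou's lemma, now yields $\chi(p'')-\chi(p')\ge c\int_{p'}^{p''}\chi^2$. So $\chi'\ge c\chi^2$ almost everywhere. As $\chi$ is increasing, $1/\chi(p)\ge c(p_c-p)$. $\square$

**Corollary 4.7.** *Let $G$ be nonamenable, unimodular and transitive. For $1<q\le2$, we have $\mathsf{FRC}_p\ne\mathsf{WRC}_p$ on an interval with left endpoint $p_c$. For the Ising model, there is $\beta_1>\beta_c$ such that, for $\beta\in(\beta_c,\beta_1]$, the free state has exponentially decaying spin correlations and is not a mixture of the plus and minus states.*

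*Proof.* For $q>1$, equal free and wired measures have at most one infinite cluster; see [21] or [17, Section 3]. For $q=2$, the free spin correlation is $\tau_p(x,y)$. In the plus and minus states, the correlation is at least the square of the spontaneous magnetization. $\square$

**Question 4.8.** Does Theorem 4.1 hold on every nonamenable quasi-transitive graph?

## 5. Graphs with no nonuniqueness phase

Let $\mathbb T$ be the $3$-regular tree, and let $X$ be the Cartesian product $\mathbb T\times\mathbb Z^2$, which has degree $7$. Define $G_{m,n}$ on the vertex set $X\times\mathbb Z_m\times\mathbb Z_n$ by joining distinct vertices $(x,i,s)$ and $(y,j,t)$ when $x=y$, or when $x\sim y$ and $i=j$. This is a Cayley graph of
$$(\mathbb Z_2*\mathbb Z_2*\mathbb Z_2)\times\mathbb Z^2\times\mathbb Z_m\times\mathbb Z_n .$$
It is nonamenable and has one end.

**Theorem 5.1.** *For every $q>2$, there are $m,n$ such that, for every $p$, both $\mathsf{FRC}_p$ and $\mathsf{WRC}_p$ on $G_{m,n}$ a.s. have at most one infinite cluster. In particular,*
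$$p_c^{\rm free}=p_u^{\rm free}<1\qquad\text{and}\qquad p_c^{\rm wired}=p_u^{\rm wired}<1 .$$

The vertices with a given $x$ form a **block**, which is a complete graph on $N:=mn$ vertices. Those with a given $(x,i)$ form a **cell**. Those with a given tree coordinate form a **layer**. Two blocks are **horizontal neighbours** if they are adjacent and lie in one layer. Two cells are horizontal neighbours if their blocks are and they have the same $i$.

The idea is that each block has a first-order transition, and that the blocks of a layer pass through it together.

As in Bollobás, Grimmett and Janson [9], colour each cluster red with probability $1/q$, independently. In the wired case, the cluster of $g$ is always red. In a finite volume $\Lambda$, the red set $R$ has probability proportional to
$$(1+v)^{e(R)}Z_{q-1}(\Lambda\setminus R).\tag{5.1}$$
Here $e(R)$ counts the edges with two red endpoints, and $Z_{q-1}$ is the partition function with cluster weight $q-1$. Given $R$, the edges with two red endpoints are independently open with probability $p$. The nonred vertices carry an independent random-cluster configuration with cluster weight $q-1$.

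We take $\Lambda$ to be a union of blocks. The coloured measures converge as $\Lambda\uparrow V$, because under a monotone coupling the connections among finitely many vertices eventually stabilize. The limits are invariant, and in the wired limit all infinite clusters are red.

Our first lemma expresses the first-order transition of [9] in the form that we need: the red part of a complete graph is exponentially unlikely to be critical.

**Lemma 5.2.** *Let $q>2$. There is $\epsilon\in(0,1/2)$ such that, on the complete graph with $N$ vertices, for all large $N$ and all $v$ with $1/2\le vN\le2q$,*
$$\mathbf P\big(\,\big|v|R|-1\big|\le\epsilon\big)\le \mathrm e^{-\epsilon N}.$$

*Proof.* Otherwise there is a sequence with $N\to\infty$, $vN\to\lambda$, and integers $r$ such that $vr\to1$ and $\mathbf P(|R|=r)=\mathrm e^{-o(N)}$. Given $|R|=r$, let $\delta_N$ be the probability that two independent uniform vertices are distinct, nonred and connected. Pass to a subsequence along which $\delta_N\to\delta$.

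Suppose that $\delta=0$. Integrate the logarithmic derivative of $Z_{q-1}$ from weight $0$ to weight $v$, using (2.1) and monotonicity. For the complete graph on $s\le N$ vertices, with two-point connection probability $\tau$, this gives
$$-O(1)\le\log Z_{q-1}-s\log(q-1)-\binom s2\frac v{q-1}\le\binom s2v\tau .$$
For $s=N-r$, the upper bound is $O(N\delta_N)=o(N)$. By (5.1) and Stirling's formula, $x=1/\lambda$ must maximize over $[0,1]$ the function
$$f(x):=-x\log x-(q-1)y\log y+\frac\lambda2\big(x^2+(q-1)y^2\big),\qquad y:=\frac{1-x}{q-1}.$$
We have $f'(x)=u(x)-u(y)$, where $u(t):=\lambda t-\log t$ has its unique minimum at $1/\lambda$. Every maximizer is interior. Hence $y=x$, so $x=1/q$ and $\lambda=q$. But at that point $f''=0$ and
$$f'''=q^2\big(1-(q-1)^{-2}\big)>0,$$
so it is not a maximum.

Suppose that $\delta>0$. Given $|R|=r$, with probability bounded below there is a nonred cluster with at least $\delta N/2$ vertices, and there are $(\mathrm e^{-1}+o(1))/v$ isolated red vertices. Recolour a largest nonred cluster red. This operation divides the probability by $q-1$ and is at most $N$-to-one. So with probability $\mathrm e^{-o(N)}$ we have both $v|R|\ge1+\delta/5$ and at least $(\mathrm e^{-1}-o(1))/v$ isolated red vertices.

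Given such an $R$, however, the expected number of isolated red vertices is
$$|R|\,\mathrm e^{-v|R|}+O(1)\le(\mathrm e^{-1}-c)/v .$$
Changing one edge changes this number by at most $2$. The edge-exposure martingale has total conditional variance $O(N)$, so Bernstein's inequality makes the required deviation exponentially unlikely. This is again a contradiction. $\square$

Next we need a Peierls estimate that holds at every $p$. Chessboard estimates are unavailable, since reflection positivity fails for noninteger $q$ [8]. We use instead the following theorem of Rinott and Saks [25] and Aharoni and Keich [1]. For points $r^1,\dots,r^l$ in a finite product of finite chains, let $r^{(1)}\le\dots\le r^{(l)}$ be obtained by sorting each coordinate. If nonnegative functions satisfy $\prod_if_i(r^i)\le\prod_ih_i(r^{(i)})$ for all such tuples, then
$$\prod_i\sum_rf_i(r)\le\prod_i\sum_rh_i(r).\tag{5.2}$$

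Write $r_u$ for the number of red vertices in a cell or block $u$. Let $\mathbf P$ denote either coloured infinite-volume measure on $G_{m,n}$.

**Lemma 5.3.** *Let $\Gamma$ be a finite set of pairs of horizontally neighbouring cells. Let $\mathcal E$ be the event that $r_u=s_u$ for every cell in these pairs, where the $s_u$ are given. Then*
$$\mathbf P(\mathcal E)\le(1+v)^{-\Sigma/2},\qquad \Sigma:=\sum_{uu'\in\Gamma}(s_u-s_{u'})^2 .$$

*Proof.* In a finite volume, the law of the cell counts can be written as
$$\nu(r)=\nu_0(r)\,(1+v)^{-U(r)/2},\qquad U(r):=\sum_{uu'\text{ horizontal}}(r_u-r_{u'})^2,$$
with $\nu_0$ log-supermodular. To see this, note that $Z_{q-1}(\Lambda\setminus R)$ is proportional to $(q-1)^{-|R|}I(R)$, with $I$ computed for cluster weight $q-1\ge1$. It is therefore log-supermodular by (2.2). Every permutation of a cell is an automorphism, so we may evaluate it on initial segments of the cells, and it is log-supermodular in the counts. The remaining factors of $\nu$ are functions of one count or have the form $(1+v)^{r_ur_{u'}}$. For horizontal pairs, use $2r_ur_{u'}=r_u^2+r_{u'}^2-(r_u-r_{u'})^2$.

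Let $\mathcal G$ consist of the $l=2(2L+1)^2$ automorphisms that act on the $\mathbb Z^2$ coordinate by $z\mapsto\pm z+t$, where $t\in\{-L,\dots,L\}^2$. In a large volume, choose a vector $r^a\in a\mathcal E$ for each $a\in\mathcal G$. Sorting can be carried out by repeatedly replacing two vectors with their minimum and maximum. Hence $\prod_a\nu_0(r^a)\le\prod_i\nu_0(r^{(i)})$.

For $e=uu'\in\Gamma$, let $\iota_e$ be the point reflection of $\mathbb Z^2$ that exchanges $u$ and $u'$. For all but $O(L)$ elements $a\in\mathcal G$, we also have $a\iota_e\in\mathcal G$. On the pair $ae$, the vectors $r^a$ and $r^{a\iota_e}$ then take the values $(s_u,s_{u'})$ and $(s_{u'},s_u)$. Rematching these four values removes both squared differences. On a fixed pair of cells, these rematchings involve disjoint pairs of vectors. Since the sorted matching minimizes the sum of squared differences,
$$\sum_iU(r^{(i)})\le\sum_aU(r^a)-(l-O(L))\,\Sigma .$$
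Now (5.2) gives
$$\prod_{a\in\mathcal G}\nu(a\mathcal E)\le(1+v)^{-(l-O(L))\Sigma/2}.$$
Pass to infinite volume, where every factor on the left equals $\mathbf P(\mathcal E)$. Take $l$-th roots and let $L\to\infty$. $\square$

*Proof of Theorem 5.1.* Take $\epsilon$ from Lemma 5.2, fix $m\ge28q/\epsilon$, and let $n$ be large. If $vN\le1/2$, there is no infinite cluster, since the degree is less than $2N$. Assume for now that $1/2\le vN\le2q$. All estimates below are uniform in this range, and constants do not depend on $n$.

Call a block $x$ **low** if $vr_x<1-\epsilon$, **high** if $vr_x>1+\epsilon$, and **intermediate** otherwise. Call it **steep** if the count in one of its cells differs by more than $\epsilon n/(2q)$ from the count in a horizontal neighbour. A block is **bad** if it is intermediate or steep, and **good** otherwise. Horizontally neighbouring good blocks satisfy $v|r_x-r_y|\le\epsilon$, so they are both low or both high.

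We claim that, for every finite set $S$ of blocks,
$$\mathbf P(\text{all blocks of }S\text{ are bad})\le \mathrm e^{-cn|S|}.\tag{5.3}$$
There are $7nN$ edges leaving a block, and each changes (5.1) by a factor between $1$ and $1+v$. Given all colours outside it, a block is therefore intermediate with probability at most $\mathrm e^{14qn-\epsilon N}\le \mathrm e^{-n}$.

If $k$ given blocks are steep, choose an offending pair of cells for each, together with the two counts. There are at most $(4m(n+1)^2)^k$ choices, and each involves at least $k/2$ distinct pairs. By Lemma 5.3, each choice has probability at most $\mathrm e^{-c'nk}$. If all of $S$ is bad, then at least half of it is intermediate or at least half is steep. This proves (5.3).

Identify the blocks of a layer with $\mathbb Z^2$. A **bad cluster** is a component of bad blocks in a layer, with diagonal adjacency allowed. By (5.3) and the planar Peierls argument, a.s. all bad clusters are finite, and each layer has a unique infinite component of good blocks. We call this component the **sea**. It is entirely low or entirely high. Every block outside the sea lies in $\widehat S$ for some bad cluster $S$, where $\widehat S$ is the set of blocks of the same layer within $\ell^\infty$-distance $|S|$ of $S$. Note that $|\widehat S|\le9|S|^2$.

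*Case 1: every sea is a.s. low.* We show that there is no infinite cluster. Condition on the colours. From a given vertex, the expected number of open edges to red vertices of its own block is at most $1-\epsilon$ if that block is low. For an adjacent block, the corresponding number is at most $pn\le2q/m$. These bounds form a deterministic kernel on $X$ with row sums at most
$$1-\epsilon+14q/m\le1-\epsilon/2 .$$
So a.s. no infinite open red path stays in low blocks. Moreover, consider open red self-avoiding paths from a given vertex of block $x$ to block $y$ whose interior vertices lie in low blocks. Their expected number is at most $A(x,y)$, for a deterministic kernel $A$ with row sums at most $C$.

An infinite open red self-avoiding path from $o$ must visit infinitely many blocks that are not low. Its first such vertex after $o$ lies in some $\widehat S_1$. From its last visit to $\widehat S_1$, follow it to the next such vertex, which lies in some $\widehat S_2$, and continue in this way. The bad clusters $S_i$ are distinct, hence disjoint, and the connecting subpaths are edge-disjoint.

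At most $C^k$ diagonally connected sets $S$ of size $k$ have a given block in $\widehat S$. By (5.3), the probability of completing $l$ stages is at most
$$\Big(C\sum_{k\ge1}C^k\,\mathrm e^{-cnk}\cdot9k^2N\Big)^l .$$
For large $n$, this tends to zero with $l$. There is thus no infinite red cluster. Each cluster is red with probability at least $1/q$, so there is no infinite cluster at all.

*Case 2: some sea is high with positive probability.* We show that its layer then contains an infinite open path. Given the colours, the red graph in a high block $x$ is a supercritical Erdős–Rényi graph. Let $C_x$ be its largest component, with ties broken at random. With probability $1-o(1)$ as $n\to\infty$, we have $|C_x|\ge cN$. Given its size, $C_x$ is a uniform subset of the red vertices of the block.

Let $x,y$ be horizontally neighbouring blocks that are good and high. Some cell of $x$ has at least $n/(2q)$ red vertices, and the corresponding cell of $y$ has at least $n/(4q)$. With probability $1-o(1)$, each of $C_x$ and $C_y$ has at least $cn$ vertices in the respective cell. As $pn^2\to\infty$, they are joined by an open edge with probability $1-o(1)$.

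Call a block **defective** if it is bad, or if it is good and high and one of these links to a good high horizontal neighbour fails. Given the colours, failures at blocks with pairwise distances greater than $2$ are independent. Together with (5.3), this shows that any $k$ blocks of a layer are all defective with probability at most $\delta^k$, where $\delta\to0$ as $n\to\infty$. The Peierls argument gives a.s. an infinite component of nondefective blocks, necessarily inside the sea. If the sea is high, the sets $C_x$ along this component form an infinite open cluster within the layer.

Case 1 cannot hold at $vN=2q$. Indeed, $\mathbf E r_x\ge N/q$, while a low block has $r_x<N/(2q)$. So a block fails to be low with probability at least $1/(2q)$, whereas it lies outside the sea with probability $o(1)$. Percolation within a layer is an increasing event, so it also has positive probability when $vN>2q$.

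We have shown that, for every $p$, either there is a.s. no infinite cluster, or each vertex lies in an infinite open cluster of its own layer with some probability $\theta>0$. Consider the second alternative, with $p<1$. Any two vertices lie in a union of layers indexed by a finite subtree of $\mathbb T$. This subgraph is connected and amenable, and the configuration on it is $\mathbb Z^2$-invariant with finite energy. By the Burton–Keane theorem [10, 12], it contains at most one infinite cluster. FKG now shows that any two vertices are connected with probability at least $\theta^2$. By Proposition 2.2, the infinite cluster of $G_{m,n}$ is unique. $\square$

Häggström, Jonasson and Lyons [17, Section 4] also asked whether all four critical values can coincide on a nonamenable graph. Theorem 4.1 excludes this for $q\le2$ on unimodular transitive graphs. For $q>2$, the transition is expected to be discontinuous on every such graph [20], which suggests the following.

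**Question 5.4.** Is $p_c^{\rm wired}(q)<p_c^{\rm free}(q)$ for every $q>2$ on every nonamenable transitive graph?

## References

1. Aharoni, R. and Keich, U. (1996) A generalization of the Ahlswede–Daykin inequality, *Discrete Math.* **152**, 1–12.
2. Aizenman, M. (1982) Geometric analysis of $\phi^4$ fields and Ising models, *Comm. Math. Phys.* **86**, 1–48.
3. Aizenman, M., Chayes, J.T., Chayes, L. and Newman, C.M. (1988) Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models, *J. Statist. Phys.* **50**, 1–40.
4. Aizenman, M. and Newman, C.M. (1984) Tree graph inequalities and critical behavior in percolation models, *J. Statist. Phys.* **36**, 107–143.
5. Benjamini, I., Lyons, R., Peres, Y. and Schramm, O. (1999) Group-invariant percolation on graphs, *Geom. Funct. Anal.* **9**, 29–66.
6. Benjamini, I. and Schramm, O. (1996) Percolation beyond $\mathbb Z^d$, many questions and a few answers, *Electron. Commun. Probab.* **1**, 71–82.
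7. Benjamini, I. and Schramm, O. (2001) Percolation in the hyperbolic plane, *J. Amer. Math. Soc.* **14**, 487–507.
8. Biskup, M. (1998) Reflection positivity of the random-cluster measure invalidated for noninteger $q$, *J. Statist. Phys.* **92**, 369–375.
9. Bollobás, B., Grimmett, G. and Janson, S. (1996) The random-cluster model on the complete graph, *Probab. Theory Related Fields* **104**, 283–317.
10. Burton, R.M. and Keane, M. (1989) Density and uniqueness in percolation, *Comm. Math. Phys.* **121**, 501–505.
11. Duminil-Copin, H. and Tassion, V. (2016) A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* **343**, 725–745.
12. Gandolfi, A., Keane, M.S. and Newman, C.M. (1992) Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses, *Probab. Theory Related Fields* **92**, 511–527.
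13. Fortuin, C.M. and Kasteleyn, P.W. (1972) On the random-cluster model. I, *Physica* **57**, 536–564.
14. Grimmett, G. (2006) *The Random-Cluster Model.* Springer, Berlin.
15. Grimmett, G. and Janson, S. (2009) Random even graphs, *Electron. J. Combin.* **16**, R46.
16. Häggström, O. (1996) The random-cluster model on a homogeneous tree, *Probab. Theory Related Fields* **104**, 231–253.
17. Häggström, O., Jonasson, J. and Lyons, R. (2002) Explicit isoperimetric constants and phase transitions in the random-cluster model, *Ann. Probab.* **30**, 443–473. arXiv:math/0008191.
18. Hutchcroft, T. (2019) Percolation on hyperbolic graphs, *Geom. Funct. Anal.* **29**, 766–810.
19. Hutchcroft, T. (2020) Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs, *J. Amer. Math. Soc.* **33**, 1101–1165.
20. Hutchcroft, T. (2023) Continuity of the Ising phase transition on nonamenable groups, *Comm. Math. Phys.* **404**, 227–286. Theorem numbers refer to arXiv:2007.15625.
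21. Jonasson, J. (1999) The random cluster model on a general graph and a phase transition characterization of nonamenability, *Stochastic Process. Appl.* **79**, 335–354.
22. Lyons, R. and Schramm, O. (1999) Indistinguishability of percolation clusters, *Ann. Probab.* **27**, 1809–1836.
23. Newman, C.M. and Wu, C.C. (1990) Markov fields on branching planes, *Probab. Theory Related Fields* **85**, 539–552.
24. OpenAI (2026) Nonuniqueness of percolation on nonamenable quasi-transitive graphs, preprint, github.com/openai/math.
25. Rinott, Y. and Saks, M. (1993) Correlation inequalities and a conjecture for permanents, *Combinatorica* **13**, 269–277.
26. Schonmann, R.H. (2001) Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs, *Comm. Math. Phys.* **219**, 271–322.
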